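\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{Cuts, Telescopic Systems and Orbit Equivalence for Metanilpotent and Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is conjectured that every free minimal action of a countable amenable group on the Cantor set is topologically orbit equivalent to an action of $\ZM$. Giordano, Matui, Putnam and Skau proved this for finitely generated abelian groups. We prove it for every finitely generated virtually metanilpotent group. This settles the conjecture for all finitely generated linear groups, over any field, and for all finitely generated metabelian groups. Many of these groups, such as $\ZM\wr\ZM$, have infinite asymptotic dimension. The main step is to construct a sequence of clopen sets, each of which cuts the orbits into pieces of bounded size, such that no point lies in infinitely many of them. It follows that the orbit relation embeds continuously into tail equivalence, and an absorption argument turns this embedding into an orbit equivalence.
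\end{abstract}

\section{Introduction}

\noindent By the theorems of Dye and of Ornstein and Weiss \cite{OW}, the orbits of an ergodic measure preserving action of an amenable group are, up to a null set, those of a single transformation. The topological theory was started by Giordano, Putnam and Skau \cite{GPS95}. They showed that minimal homeomorphisms of the Cantor set are classified up to orbit equivalence by their invariant measures. The central conjecture of their program is that {\em every free minimal action of a countable amenable group on the Cantor set is orbit equivalent to a minimal action of $\ZM$}.

No null set may be discarded here, and this is the source of the difficulty. A nested sequence of F\o lner tilings produces an approximately finite (AF) subrelation of the orbit relation \cite{Fo}, but some orbits stay divided by the boundaries of the tiles forever. These orbits have to be put back by an {\em absorption theorem} \cite{GPS04,GMPSabs,Ma}. Giordano, Matui, Putnam and Skau did this for $\ZM^2$ \cite{GMPS08} and then for all finitely generated abelian groups \cite{GMPS10}. Their proof relies on Euclidean geometry and on a finite induction governed by the dimension. To our knowledge, this is the most general class of groups for which the conjecture has been established in the literature. For arbitrary amenable groups, Glasner and Liu \cite{GL} have recently found a minimal homeomorphism with the same invariant measures as the action. This determines the candidate $\ZM$-action, but does not compare the orbits.

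A related line of work concerns embeddings of orbit relations into the relation $E_0$ of eventual equality of binary sequences. Such embeddings were constructed by Gao and Jackson \cite{GJ} for abelian groups, by means of orthogonal marker regions. Borel embeddings were then obtained for locally nilpotent groups \cite{SS} and, through finite asymptotic dimension, for polycyclic groups and free actions of the lamplighter group \cite{CJMST}. The continuous versions of these notions are compared in \cite{KJ}. These methods use the finite dimensionality of finitely generated subgroups, which already fails for $\ZM\wr\ZM$, since it contains $\ZM^n$ for every $n$.

In the present work the conjecture is proved for a class of groups which contains $\ZM\wr\ZM$ and all finitely generated amenable linear groups.

\subsection{Cantor systems and cuts}

\noindent Throughout, $G$ is a group with a finite symmetric generating set $S\ni 1$, acting freely by homeomorphisms on a Cantor set $X\subset\RM$. The orbit relation $\Rr=\{(x,gx)\}$ carries the topology of $X\times G$. Two equivalence relations on Cantor sets are {\em orbit equivalent} if a homeomorphism carries one onto the other. We regard $X$ as a graph, in which $x$ is adjacent to $sx$ for $s\in S$. More generally, for a finite symmetric set $K\subset G$, the {\em $K$-components} of a subset of $X$ are its connected components for the edges $(x,gx)$, $g\in K$.

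A {\em patch} is a nonempty finite subset of an orbit. A patch $Q$ has {\em diameter in} $D\subset G$ if $Q\subset Dx$ for every $x\in Q$. Its {\em boundary} is
$$\partial Q=\{x\in X\ :\ Sx \mbox{ meets both } Q \mbox{ and } X\setminus Q\}\ \subset\ SQ .$$
A family of patches is {\em local} if all its members have diameter in one finite set and if, for every finite $F\subset G$, the set of those $x$ for which $Fx$ is a member is clopen. A map $\pi:X\to X$ is {\em local} if $\pi(x)=g(x)x$ with $g:X\to G$ locally constant. An indexed family of subsets of $X$ has {\em $K$-multiplicity} at most $\mu$ if every set $Kx$ meets at most $\mu$ of its members.

Since the action is free, the order induced by $\RM$ on $Fx$ is locally constant in $x$, for each finite $F$. Whenever a choice has to be made in a patch of bounded diameter, we make the first possible one for this order. All such constructions therefore give clopen sets and local families. The following standard fact will also be used. If $F\ni1$ is finite and symmetric, then $X$ has a continuous colouring with $|F|$ colours such that $x$ and $gx$ have different colours for $g\in F\setminus\{1\}$, and such that every $Fx$ contains a point of the first colour. To see this, partition $X$ into finitely many clopen sets, each disjoint from its translates by $F\setminus\{1\}$, and colour these sets greedily one after the other.

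\begin{defi}
{\rm A {\em cut} is a clopen set $C\subset X$ such that the $S$-components of $X\setminus C$ have bounded cardinality. A sequence of cuts $(C_n)_{n\geq1}$ is {\em point-finite} if every point of $X$ belongs to finitely many $C_n$.}
\end{defi}

\noindent The number of cuts through a point is not required to be bounded.

\subsection{Main results}

\noindent A group is {\em metanilpotent} if it has a nilpotent normal subgroup with nilpotent quotient.

\begin{teo}\label{main}
Let $G$ be a finitely generated virtually metanilpotent group. Every free minimal action of $G$ on the Cantor set is orbit equivalent to a minimal action of $\ZM$.
\end{teo}

\noindent A finitely generated amenable linear group is virtually solvable \cite{Ti}, hence virtually nilpotent-by-abelian by the Lie--Kolchin--Mal'cev theorem. Together with \cite[Theorem 2.2]{GPS95}, this gives:

\begin{cor}
The conjecture holds for every finitely generated metabelian group, and for every finitely generated amenable subgroup of $GL_n(k)$, where $k$ is any field. Two free minimal Cantor actions of such groups are orbit equivalent if and only if a homeomorphism carries the set of invariant probability measures of one onto that of the other.
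\end{cor}

\noindent The proof is organized as follows.

\vspace{.1cm}

\noindent $\bullet$ Section \ref{sec-tel} introduces {\em telescopic systems}. At each scale, such a system covers $X$ by two families of patches. The first family has a multiplicity which grows with the scale, but which is controlled on much larger balls. The second has a multiplicity bounded by an absolute constant. We show that a telescopic system yields a point-finite sequence of cuts.

\vspace{.1cm}

\noindent $\bullet$ Sections \ref{sec-met} and \ref{sec-walls} construct telescopic systems. We tile the orbits of a subgroup of the nilpotent kernel in such a way that the walls of the tiles are sparse in the whole $G$-orbit. Neighbourhoods of these walls form the first family. Away from them the action looks like an action of the quotient group, and this gives the second family. The outcome is:

\begin{teo}\label{cuts}
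Every free action of a finitely generated virtually metanilpotent group on the Cantor set admits a point-finite sequence of cuts.
\end{teo}

\noindent $\bullet$ In section \ref{sec-tail} we deduce that the orbit relation of any such action, minimal or not, embeds continuously into $E_0$.

\vspace{.1cm}

\noindent $\bullet$ Section \ref{sec-abs} contains the absorption argument. It requires no transversality or \'etaleness of the boundary, and it proves the following statement, which with Theorem \ref{cuts} implies Theorem \ref{main}.

\begin{teo}\label{absorb}
Let $G$ be finitely generated and elementary amenable. If a free minimal action of $G$ on the Cantor set admits a point-finite sequence of cuts, then it is orbit equivalent to a minimal action of $\ZM$.
\end{teo}

\begin{remark}
{\rm 1) The idea of correcting a partition successively at all smaller scales is due to Gao and Jackson \cite{GJ}; see also \cite{SS,CJMST}. Nested thickenings with disjoint boundaries are a classical device of dimension theory \cite{Os}. Covers by two kinds of families, at very different scales, occur in the work of Zhu and Wu \cite{ZW} on the transfinite asymptotic dimension of the metric space $\ZM\wr\ZM$. The use of distributed algorithms to build continuous colourings follows \cite{Be}. Balls of random radii, combined with the local lemma, appear in \cite{GKL,BY}.

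\vspace{.1cm}

\noindent 2) We do not settle the conjecture for all amenable groups, or even for all solvable groups. The absolute bound on the multiplicity of the second family comes from the polynomial growth of the quotient group, and our argument needs it.}
\end{remark}

\section{Telescopic Systems}\label{sec-tel}

\noindent In this section $G$ is any finitely generated group.

\subsection{Surgery and thickenings}

\begin{lem}\label{surgery}
Let $C$ be a cut and $\Qq$ a local family of patches. Let $C'$ be a clopen set which contains $C\setminus\bigcup\Qq$ and all the boundaries $\partial Q$, $Q\in\Qq$. Then $C'$ is a cut.
\end{lem}

\pf If a component of $X\setminus C'$ meets some $Q\in\Qq$, it is contained in $Q$, because it avoids $\partial Q$. Otherwise it is disjoint from $C$. \fin

Let $K\supset S$ be finite and symmetric, and let $\Pp$ be a local family with union $U$. The {\em $K$-thickenings} of $P\in\Pp$ are the increasing patches
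$$P^{(0)}=P,\qquad P^{(i+1)}=K^4P^{(i)}\cap KU .$$

\begin{lem}\label{thick}
Suppose that $\Pp$ has $K^{4k+2}$-multiplicity at most $\mu$.
\begin{itemize}
\item[(i)] Each set $Kx$ meets $U\cap\partial P^{(i)}$ for at most $\mu$ pairs $(P,i)$ with $P\in\Pp$ and $1\leq i\leq k$.
\item[(ii)] If the members of $\Pp$ have diameter in $D$, then $P^{(k)}\subset K(DK^6)^{\mu}P$.
\end{itemize}
\end{lem}

\pf (i) If $Kx$ meets $\partial P^{(i)}$, then $P$ meets $K^{4k+2}x$. So it is enough to show that each $P$ contributes at most one index. Suppose that $Kx$ contains $y\in\partial P^{(i)}$ and $y'\in U\cap\partial P^{(i')}$, with $i<i'$. Then $Sy'\subset SK^2SP^{(i)}\subset K^4P^{(i)}$ and $Sy'\subset KU$. Hence $Sy'\subset P^{(i+1)}\subset P^{(i')}$, a contradiction.

(ii) Let $z\in P^{(k)}$. There are points $z_0\in P$, $z_1,\dots,z_k=z$ with $z_{j+1}\in K^4z_j$, and members $P_0=P,P_1,\dots,P_k$ of $\Pp$ with $z_j\in KP_j$. We have $P_{j+1}\subset DK^6P_j$. All the $P_j$ meet $K^{4k+1}z_0$, so at most $\mu$ of them are distinct. After deleting the loops of the sequence $(P_j)$, fewer than $\mu$ steps lead from $P_0$ to $P_k$. \fin

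\noindent It will be important that the bound in (ii) does not involve $k$.

\subsection{From telescopic systems to cuts}

\begin{defi}\label{tel}
{\rm A {\em telescopic system} consists of a positive integer $c$ and, for each $m\geq1$, of a positive integer $\mu_m$, two finite symmetric sets $K_m,D_m\supset S$, and two local families $\Pp_m,\Bb_m$ with unions $U_m,U'_m$, such that:
\begin{itemize}
\item[(T1)] $\Pp_m$ has $K_m^{4\mu_{m+1}+2}$-multiplicity less than $\mu_m$;
\item[(T2)] $\Bb_m$ has $K_m^{4c+2}$-multiplicity less than $c$, and $K_m^2(X\setminus U_m)\subset U'_m$;
\item[(T3)] the patches $SP^{(\mu_{m+1})}$, $P\in\Pp_m$, and $SB^{(c)}$, $B\in\Bb_m$, have diameter in $D_m$, and $D_mK_m\subset K_{m+1}$.
\end{itemize}
The thickenings in (T3) are $K_m$-thickenings, each taken in its own family.}
\end{defi}

\begin{prop}\label{telcuts}
An action with a telescopic system admits a point-finite sequence of cuts.
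\end{prop}

\noindent The $n$-th cut will be obtained from the trivial cut $X$ by surgeries at the levels $n-1,\dots,1$. Inside $U_m$, different cuts are moved onto the boundaries of different thickenings. Outside $U_m$ they are allowed to pile up, but only finitely many can do so at any place. At the lower levels each pile is moved as a single object, and the families $\Bb_m$ ensure that at most $c$ piles ever meet.

\medskip

\pf {\it Step 1.} We define clopen sets $A_n^m$ and $W_n^m$ for $1\leq m\leq n$, by induction on $n$ and descending induction on $m$. Put
$$A_n^n=X,\qquad W_n^n=X\setminus U_n .$$
Let $m<n$. If $P\in\Pp_m$ meets $A_n^{m+1}$, let $i$ be the number of indices $n'$ with $m<n'\leq n$ such that $P$ meets $A_{n'}^{m+1}$, and {\em assign} the pair $(P,i)$ to $n$. In the same way, using the sets $W_{n'}^{m+1}$, assign to $n$ a pair $(B,i)$ for each $B\in\Bb_m$ which meets $W_n^{m+1}$. No pair is assigned to two different indices. With the unions taken over the pairs assigned to $n$, set
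$$A_n^m=U_m\cap\bigcup\partial P^{(i)},\qquad W_n^m=(W_n^{m+1}\setminus U'_m)\cup\bigcup\partial B^{(i)} .$$

\noindent{\it Step 2. The family $(A_n^m)_{n\geq m}$ has $K_m$-multiplicity at most $\mu_m$, and the family $(W_n^m)_{n\geq m}$ has $K_m$-multiplicity at most $c$.}

It suffices to consider the indices $n\leq N$, for an arbitrary $N$. We use descending induction on $m$, the case $m=N$ being trivial. By (T3), each member of $\Pp_m$ or $\Bb_m$ lies in a set $K_{m+1}x$. Hence the assigned pairs $(P,i)$ have $i\leq\mu_{m+1}$, and the assigned pairs $(B,i)$ have $i\leq c$.

By (T1) and Lemma \ref{thick}(i), $K_mx$ meets fewer than $\mu_m$ of the sets $A_n^m$ with $n>m$. This proves the first assertion. If $K_mx$ meets $W_m^m$, then $K_mx\subset U'_m$, and the same lemma shows that $K_mx$ meets fewer than $c$ of the sets $W_n^m$ with $n>m$. If $K_mx$ does not meet $W_m^m$, we use the inclusion $W_n^m\subset D_mW_n^{m+1}$. Whenever $K_mx$ meets $W_n^m$, the set $K_{m+1}x$ meets $W_n^{m+1}$, and this happens for at most $c$ indices.

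\vspace{.1cm}

\noindent{\it Step 3. For $m\leq n$, the following set is a cut:}
$$C_n^m=A_n^m\cup\bigcup_{m\leq j<n}W_{j,n}^m,\qquad\mbox{where}\quad W_{j,n}^m=W_j^m\cap D_mD_{m+1}\cdots D_jA_n^{j+1}.$$
Indeed $C_n^n=X$. Suppose that $C_n^{m+1}$ is a cut. Let $\Qq$ consist of the patches $P^{(i)}$ with $(P,i)$ assigned to $n$ and, for $m<j<n$, of the patches $B^{(i)}$ such that $(B,i)$ is assigned to $j$ and $B$ meets $W_{j,n}^{m+1}$.

A point of $A_n^{m+1}$ which is not covered by $\Qq$ lies outside $U_m$, hence in $W_{m,n}^m$. A point of one of the $\partial P^{(i)}$ lies in $A_n^m$ if it belongs to $U_m$, and in $W_{m,n}^m$ otherwise, by (T3). A point of $W_{j,n}^{m+1}$ which is not covered by $\Qq$ lies outside $U'_m$, hence in $W_{j,n}^m$. Finally, the boundaries $\partial B^{(i)}$ selected for $j$ lie in $W_j^m\cap D_mW_{j,n}^{m+1}\subset W_{j,n}^m$. So Lemma \ref{surgery} applies.

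\vspace{.1cm}

\noindent{\it Step 4. The sequence $(C_n^1)_{n\geq1}$ is point-finite.}

By Step 2, a point $x$ lies in at most $\mu_1$ of the sets $A_n^1$ and in at most $c$ of the sets $W_j^1$. Fix such an index $j$. Since $D_j\cdots D_1\subset K_{j+1}$, the condition $x\in W_{j,n}^1$ implies that $K_{j+1}x$ meets $A_n^{j+1}$. This holds for at most $\mu_{j+1}$ values of $n$. \fin

\section{Metanilpotent Groups}\label{sec-met}

\noindent In this section and the next, $G$ is finitely generated and virtually metanilpotent. It has a metanilpotent normal subgroup of finite index, and some term $V$ of the lower central series of that subgroup is nilpotent. Thus $V$ is normal in $G$ and nilpotent of class at most $s$, for some $s\geq1$, and $H=G/V$ is virtually nilpotent.

\subsection{Scales}

\noindent Write $\bar g$ for the image of $g$ in $H$, $|h|$ for the word length in $H$, and $H(b)$ for the ball of radius $b$. The distance from $h$ to $h'$ is $|h'h^{-1}|$. Fix a section $\sigma:H\to G$ with $\sigma(h)\in S^{|h|}$. By the Bass--Guivarc'h theorem \cite{Ba}, $|H(b)|$ is comparable to a power of $b$. Hence there is an integer $c$ such that, for all $b\geq1$,
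\begin{equation}\label{doubling}
\begin{array}{c}
\mbox{a subset of $H(2b)$ whose points are at mutual distances $>b$}\\
\mbox{has fewer than $c$ elements.}
\end{array}
\end{equation}

For positive integers $b,r$, let $K(b,r)$ be the set of elements of $G$ represented by a word in $S$ of length at most $r$, all of whose subwords have their image in $H(b)$. This set is symmetric and contains $S$. Moreover
$$S^r=K(r,r),\qquad K(b,r)K(b',r')\subset K(b+b',r+r').$$
Put $T_\beta=V\cap S^{2\beta+1}$. Then
\begin{equation}\label{KT}
K(\beta,r)\cap V\ \subset\ T_\beta^{\,r}\ \subset\ K(4\beta+2,(2\beta+1)r).
\end{equation}
For the first inclusion, write $g=s_r\cdots s_1$ and $g_i=s_i\cdots s_1$. If $g\in V$, it is the product of the elements $\sigma(\bar g_i)^{-1}s_i\sigma(\bar g_{i-1})\in T_\beta$. For the second, note that only the two incomplete factors at the ends of a subword contribute to its image in $H$.

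Only very rough estimates will be needed. Let $\log^*A$ be the number of times that $\log_2$ must be applied to $A$ to reach a number $\leq1$. For positive integers $A,B$ depending on some parameters, we write
$$A\preceq B\qquad\mbox{if}\qquad\log^*A\leq\log^*B+C,$$
where $C$ depends only on $G,S,V$. If $A\preceq B$ and $A'\preceq B$, then $A+A'$, $AA'$ and $A^{A'}$ are $\preceq B$. The words ``$b$ is large'' mean that $b$ exceeds a constant depending only on $G,S,V$.

\subsection{Nets}

\noindent When $T=T_\beta$ has been fixed, $\delta(x,y)$ denotes the least $r\geq0$ such that $y\in T^rx$, or $\infty$ if there is none.

\begin{lem}\label{net}
Let $T=T_\beta$. There are integers $a,d\preceq\beta$, depending only on $\beta$, such that:
\begin{itemize}
\item[(i)] $|T^r|\leq r^a$ for all $r\geq2$;
\item[(ii)] for every integer $q\geq2$ there are an integer $t\in[q,q^6]$ and a clopen set $M\subset X$ with $T^tM=X$ and $|M\cap T^{7t}x|\leq d$ for all $x$.
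\end{itemize}
\end{lem}

\pf (i) Let $n=|T|$. The Magnus map $x_i\mapsto1+X_i$ embeds the free nilpotent group of class $s$ and rank $n$ in the ring of noncommutative integer polynomials truncated above degree $s$. A word of length at most $r$ is sent to a polynomial whose coefficients have modulus at most $r^s$, as one sees by comparison with $(1-z)^{-r}$. There are at most $(n+1)^s$ monomials, so we may take $a=3s(n+1)^s$.

(ii) Let $J$ be the least integer with $2^J\geq q$, and put $q_j=15^jq$ and $d=30^a$. Since $|T^{q_J}|\leq d^J$, there is $j<J$ with $|T^{15q_j}|\leq d\,|T^{q_j}|$. Put $t=2q_j$, so that $q\leq t\leq2q^5\leq q^6$. Take a clopen set $M$ with $T^tM=X$ whose points are at mutual $\delta$-distances $>t$. The sets $T^{q_j}p$, for $p\in M\cap T^{7t}x$, are disjoint and contained in $T^{15q_j}x$. \fin

We call $M$ a {\em net of scale $t$}. A continuous function $\rho:M\to\{t+1,\dots,2t\}$ defines a local map
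$$\pi_\rho(x)=\min\{p\in M\ :\ \delta(x,p)\leq\rho(p)\},$$
which moves points by at most $2t$. It is immediate that
\begin{equation}\label{sphere}
\begin{array}{c}
\mbox{if $\pi_\rho$ is not constant on $T^uy$, then}\\
|\delta(y,p)-\rho(p)|\leq u\ \mbox{ for some } p\in M.
\end{array}
\end{equation}

\subsection{Colourings}

\noindent A map defined on $H$ is {\em $b$-proper} if it takes different values at any two distinct points at distance at most $b$. A {\em $b$-colouring} is a $b$-proper map $\eta:H\to\{1,\dots,|H(b)|\}$ such that every point is within distance $b$ of a point of colour $1$.

We use the following theorem of Linial \cite{Li}. In graphs of degree at most $\Delta$, a proper colouring with $N$ colours can be turned into a proper colouring with $O(\Delta^2)$ colours by a deterministic rule which inspects only the coloured ball of radius $O(\log^*N)$ about each vertex. One can then run through the new colour classes, giving each vertex the least colour not yet taken by a neighbour. This adds $O(\Delta^2)$ to the radius.

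Apply this to the graph on $H$ which joins points at distance at most $b$. We get a constant $C_0$ such that the following holds, with $\tau=C_0b(b+|H(b)|^2)$. If $\log^*N\leq b$, there is a map $\Phi:\{1,\dots,N\}^{H(\tau)}\to\{1,\dots,|H(b)|\}$ such that, for every $b$-proper $\kappa:H\to\{1,\dots,N\}$,
\begin{equation}\label{linial}
\eta(h)=\Phi\bigl(h'\mapsto\kappa(h'h)\bigr)\quad\mbox{is a $b$-colouring.}
\end{equation}
Put $\alpha=\alpha(b)=\tau+4b$, so that $\alpha\preceq b$. Until the end of this section, $T=T_{2\alpha}$.

\begin{defi}
{\rm Let $\pi$ be a local map. A point $x$ is {\em $(b,r)$-flat} for $\pi$ if $\pi$ is constant on each of the sets $T^{2\alpha r}\sigma(h)x$, $h\in H(\alpha)$.}
\end{defi}

\noindent The flat points form a clopen set. If $g\in K(\alpha,\alpha r)$, then $g\sigma(\bar g)^{-1}\in T^{2\alpha r}$ by (\ref{KT}). Hence, for a flat point $x$,
\begin{equation}\label{flat}
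\pi(gx)=\pi(\sigma(\bar g)x)\qquad\mbox{for all } g\in K(\alpha,\alpha r).
\end{equation}

\begin{lem}\label{colour}
Let $b$ be large, and let $\pi$ be a local map with $\delta(x,\pi(x))\leq\ell$ for all $x$, where $\log^*\ell\leq3b/4$. There is a continuous map $\xi:X\to\{1,\dots,|H(b)|\}$ such that, for every $(b,r)$-flat point $x$, some $b$-colouring $\eta$ satisfies
$$\xi(gx)=\eta(\bar g)\qquad\mbox{for all } g\in K(4b,4br).$$
\end{lem}

\pf Let $L=\alpha+(4\alpha+1)\ell$ and $N=|S^{2L}|$. Choose a continuous map $\gamma:X\to\{1,\dots,N\}$ which is injective on every set $S^Lx$. As $N\preceq b+\ell$ and $b$ is large, we have $\log^*N\leq b$. Define
$$\xi(y)=\Phi\bigl(h\mapsto\gamma(\pi(\sigma(h)y))\bigr).$$
Let $x$ be flat. The points $\pi(\sigma(h)x)$, $h\in H(\alpha)$, belong to $S^Lx$ and lie in different $V$-orbits. So $\kappa(h)=\gamma(\pi(\sigma(h)x))$ is injective on $H(\alpha)$. Since $N\geq|H(b)|$, it extends greedily to a $b$-proper map on $H$. For $g\in K(4b,4br)$ and $h\in H(\tau)$ we have $\sigma(h)g\in K(\alpha,\alpha r)$, and (\ref{flat}) gives $\gamma(\pi(\sigma(h)gx))=\kappa(h\bar g)$. Now use (\ref{linial}). \fin

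As a first application, we obtain covers whose number of members is independent of $r$ in a very long range.

\begin{prop}\label{cover}
For large $b$ there is an integer $N(b)\preceq b$ such that, whenever $\log^*r\leq b/2$, the space $X$ is covered by $N(b)$ clopen sets whose $K(b,r)$-components have bounded cardinality.
\end{prop}

\pf Let $d$ be given by Lemma \ref{net} for $T=T_{2\alpha}$. Put $k=d\,|H(\alpha)|+1$ and $u=2\alpha r$, and take a net $M$ of scale $t\in[3uk,(3uk)^6]$. For $1\leq j\leq k$, let $\pi_j$ be the map $\pi_\rho$ with constant radius $\rho=t+3uj$.

If $x$ is not $(b,r)$-flat for $\pi_j$, then by (\ref{sphere}) there are $h\in H(\alpha)$ and $p\in M\cap T^{3t}\sigma(h)x$ with $|\delta(\sigma(h)x,p)-t-3uj|\leq u$. The pair $(h,p)$ determines $j$, and there are fewer than $k$ such pairs. Thus every point is flat for some $\pi_j$.

Since $2t\preceq b+r$, Lemma \ref{colour} applies to each $\pi_j$ and gives a map $\xi_j$. The $k\,|H(b)|$ clopen sets
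$$\{x\ :\ x\mbox{ is flat for }\pi_j\mbox{ and }\xi_j(x)=i\}$$
cover $X$. Suppose that $x$ and $gx$ lie in one of them, with $g\in K(b,r)$. Then $\eta(\bar g)=\eta(1)$ for a $b$-colouring $\eta$, so $\bar g=1$, and $\pi_j(gx)=\pi_j(x)$ by (\ref{flat}). Each component is therefore contained in a fibre of $\pi_j$. \fin

\section{Sparse Walls}\label{sec-walls}

\subsection{Walls of bounded multiplicity}

\noindent Given $T=T_\beta$ and a local map $\pi$, the {\em wall} of $\pi$ is the clopen set
$$Z(\pi)=\{y\in X\ :\ \pi\mbox{ is not constant on }Ty\}.$$
The point of the next proposition is that $\mu$ does not depend on $\lambda$, although $S^\lambda x$ may meet very many orbits of the group generated by $T$.

\begin{prop}\label{sparse}
Let $T=T_\beta$. There is an integer $\mu(\beta)\preceq\beta$ with the following property. For every $\lambda\geq1$ there are an integer $\ell\preceq\beta+\lambda$ and a local map $\pi$ such that, for all $x$, we have $\delta(x,\pi(x))\leq\ell$ and $\pi$ takes at most $\mu(\beta)$ values on $Z(\pi)\cap S^\lambda x$.
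\end{prop}

\noindent The local lemma produces such a map near any finite set. We apply it on the members of a cover, at a different scale on each member, and compose the resulting maps.

\medskip

\pf {\it Step 1: the scales.} Let $a,d$ be as in Lemma \ref{net}. Let $b=b_0+2\lambda+4\beta+2$, where $b_0$ is a large constant, and let $N=N(b)$. Put $t_0=11d\,|S^\lambda|^2$. For $1\leq i\leq N$, choose a net $M_i$ of scale $t_i\in[t_{i-1}^4,t_{i-1}^{24}]$. Then $t_N\leq t_0^{24^N}\preceq b$. By (\ref{KT}),
$$\Omega=S^\lambda T^{6t_N}S^\lambda\subset K(b,r),\qquad\mbox{where } r=2\lambda+6(2\beta+1)t_N\preceq b .$$
The implied constants do not depend on $b_0$. So $\log^*r\leq b/2$ if $b_0$ is large enough. By Proposition \ref{cover}, $X$ is covered by clopen sets $O_1,\dots,O_N$ whose $\Omega$-components have bounded cardinality.

\vspace{.1cm}

\noindent{\it Step 2: the radii.} Fix $i$, and put $\nu=4a+6$. Given $\rho:M_i\to\{t_i+1,\dots,2t_i\}$, call $p\in M_i$ {\em critical} for $x$ if
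$$|\delta(y,p)-\rho(p)|\leq5t_{i-1}\qquad\mbox{for some } y\in S^\lambda x .$$
We claim that there is a continuous $\rho=\rho_i$ for which every $x\in O_i$ has fewer than $\nu$ critical points.

The critical points for $x$ belong to $I_x=M_i\cap T^{3t_i}S^\lambda x$, which has at most $d\,|S^\lambda|$ elements. Let $\Gamma$ be an $\Omega$-component of $O_i$. Choose the values of $\rho$ on the finite set $\bigcup_{x\in\Gamma}I_x$ independently and uniformly. Each $p\in I_x$ is critical for $x$ with probability at most $11|S^\lambda|t_{i-1}/t_i$. The sum of these probabilities is at most $t_0t_{i-1}/t_i\leq t_i^{-1/2}$. By independence, the event that $x$ has at least $\nu$ critical points has probability at most $t_i^{-\nu/2}=t_i^{-2a-3}$.

This event depends only on the restriction of $\rho$ to $I_x$. If $I_x$ meets $I_{x'}$, then $x'\in S^\lambda T^{6t_i}S^\lambda x$, and there are at most $|S^\lambda|^2(6t_i)^a\leq t_i^{2a+1}$ such points $x'$. Since $4\,t_i^{-2a-3}\,t_i^{2a+1}<1$, the Lov\'asz local lemma \cite{EL} shows that some choice avoids all these events for $x\in\Gamma$. Take the lexicographically first such choice. Different components $\Gamma$ involve disjoint subsets of $M_i$, and on the remaining points of $M_i$ we set $\rho=2t_i$. As the components are bounded, $\rho$ is continuous, and the claim is proved.

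\vspace{.1cm}

\noindent{\it Step 3: the composition.} Let $f_0$ be the identity, $f_i=\pi_{\rho_i}\circ f_{i-1}$, and $\pi=f_N$. The map $f_i$ moves points by at most $2(t_1+\dots+t_i)\leq3t_i$. So we may take $\ell=3t_N$.

Let $x\in O_i$ and $y\in Z(\pi)\cap S^\lambda x$. As $\pi$ factors through $f_i$, the map $f_i$ is not constant on $Ty$. Hence $\pi_{\rho_i}$ is not constant on $T^{5t_{i-1}}y$, a set which contains $f_{i-1}(Ty)$. By (\ref{sphere}), there is a point $p$, critical for $x$, with $\delta(y,p)\leq3t_i$. Then $f_i(y)\in M_i\cap T^{6t_i}p$. This leaves at most $\nu d$ possibilities for $f_i(y)$, and therefore for $\pi(y)$. Take $\mu(\beta)=\nu d$. \fin

\subsection{Construction of a telescopic system}

\noindent The next proposition provides one level of the system. The constant $c$ is that of (\ref{doubling}).

\begin{prop}\label{level}
For large $b$ there are integers $\mu^*(b),\theta(b)\preceq b$ with the following property. Let $r,k$ be positive integers with $\log^*(r+k)\leq b/2$, and let $K=K(b,r)$. Then there are local families $\Pp,\Bb$ and an integer $r'\preceq b+r+k$ such that:
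\begin{itemize}
\item[(i)] $\Pp$ has $K^{4k+2}$-multiplicity less than $\mu^*(b)$;
\item[(ii)] $\Bb$ has $K^{4c+2}$-multiplicity less than $c$, and covers $K^2(X\setminus\bigcup\Pp)$;
\item[(iii)] the patches $SP^{(k)}$, $P\in\Pp$, and $SB^{(c)}$, $B\in\Bb$, have diameter in $K(\theta(b),r')$.
\end{itemize}
\end{prop}

\pf Put $b'=(8c+4)b$, $\alpha=\alpha(b')$ and $T=T_{2\alpha}$. In this proof, flat means $(b',r)$-flat. Let $E=K^2S^\alpha T^{2\alpha r}$, and choose $\lambda\preceq b+r+k$ such that $E^{-1}K^{4k+2}\subset S^\lambda$. Let $\pi$ and $\ell\preceq b+r+k$ be given by Proposition \ref{sparse}.

(i) Let $\Pp$ consist of the nonempty sets $E\,(Z(\pi)\cap\pi^{-1}(p))$, $p\in X$. If such a set meets $K^{4k+2}x$, then $\pi$ takes the value $p$ on $Z(\pi)\cap S^\lambda x$. So (i) holds with $\mu^*(b)=\mu(2\alpha)+1$.

(ii) A point which is not flat belongs to $S^\alpha T^{2\alpha r}Z(\pi)$. Since $\bigcup\Pp=EZ(\pi)$, all points of $K^2(X\setminus\bigcup\Pp)$ are flat. For large $b$ we have $\log^*\ell\leq3b'/4$, so Lemma \ref{colour}, applied with $b'$, gives a map $\xi$. For each flat point $y$ there is $h\in H(b')$ with $\xi(\sigma(h)y)=1$. Take the first such $h$ in a fixed enumeration, and set $\phi(y)=\pi(\sigma(h)y)$. Let $\Bb$ be the partition of the set of flat points into the fibres of $\phi$.

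Suppose that $K^{4c+2}x$ contains a flat point $y_0$, and let $\eta$ be the $b'$-colouring associated with $y_0$. Any flat point $y\in K^{4c+2}x$ is of the form $gy_0$ with $g\in K(b',b'r)$. If $h$ is the element chosen for $y$, then $\sigma(h)g\in K(2b',2b'r)$. Lemma \ref{colour} and (\ref{flat}) give
$$\eta(h\bar g)=\xi(\sigma(h)y)=1,\qquad\phi(y)=\pi(\sigma(h\bar g)y_0).$$
Thus $\phi(y)$ is determined by a point of $H(2b')$ of colour $1$. By (\ref{doubling}), there are fewer than $c$ such points.

(iii) The members of $\Pp$ have diameter in $ET^{2\ell}E^{-1}$, and those of $\Bb$ in $S^{b'}T^{2\ell}S^{b'}$. By (\ref{KT}), both sets lie in some $D=K(b'',r'')$, where $b''\preceq b$ depends only on $b$, and $r''\preceq b+r+k$. Put $\mu=\max(\mu^*(b),c)$ and $F=K^2(DK^6)^\mu D$. By Lemma \ref{thick}(ii), the patches in (iii) have diameter in $FF^{-1}$. So we may take $\theta(b)=2(\mu+1)(b''+6b)$ and $r'=2(\mu+1)(r''+6r)$. \fin

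\noindent{\it Proof of Theorem \ref{cuts}.} Choose $b_1$ large, and put
$$b_{m+1}=\theta(b_m)+2b_m,\qquad\mu_m=\mu^*(b_m).$$
These numbers are fixed before any family is chosen, and $\mu_{m+1}\preceq b_m$. We now define integers $r_m$ with $\log^*r_m\leq b_m/4$, starting from $r_1=1$. Given $r_m$, we have $\log^*(r_m+\mu_{m+1})\leq b_m/2$. So Proposition \ref{level} applies with $(b,r,k)=(b_m,r_m,\mu_{m+1})$, and gives $\Pp_m$, $\Bb_m$ and $r'$. Put
$$K_m=K(b_m,r_m),\qquad D_m=K(\theta(b_m),r'),\qquad r_{m+1}=r'+r_m .$$
Then $r_{m+1}\preceq b_m+r_m$, with a constant independent of $m$. Since $b_m\geq b_1$ is large,
$$\log^*r_{m+1}\leq b_m/2\leq b_{m+1}/4,$$
and the induction continues. We have $D_mK_m\subset K_{m+1}$, so these data form a telescopic system. Proposition \ref{telcuts} ends the proof. \fin

\section{From Cuts to Tail Equivalence}\label{sec-tail}

\noindent From now on, $G$ is again an arbitrary finitely generated group. Two points of a product $\prod_{n\geq1}A_n$ of finite sets are {\em tail equivalent} if they differ in finitely many coordinates. Binary coding embeds this relation continuously into $E_0$. The following argument is of a standard kind; compare \cite{GJ,KJ}.

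\begin{prop}\label{tail}
If the action admits a point-finite sequence of cuts, there are finite sets $A_n$ and a continuous injection $\phi:X\to\prod A_n$ such that $(x,y)\in\Rr$ if and only if $\phi(x)$ and $\phi(y)$ are tail equivalent.
\end{prop}

\pf Let $p_0$ be the identity. For $n\geq1$, let $p_n(x)$ be the least point of the component of $x$ in $X\setminus C_n$, with $p_n(x)=x$ for $x\in C_n$. These maps are local, so $p_n(x)=g_n(x)p_{n-1}(x)$ with $g_n:X\to G$ locally constant. Choose a finite clopen partition of $X$ so fine that $g^{-1}O$ has diameter less than $1/n$ in $\RM$, for every atom $O$ and every value $g$ of one of the functions $g_n\cdots g_{j+1}$, $0\leq j<n$. Let $\phi_n(x)$ be the pair formed by $g_n(x)$ and the atom containing $p_n(x)$, and let $\phi=(\phi_n)_{n\geq1}$.

If $(x,y)\in\Rr$, a path from $x$ to $y$ avoids $C_n$ for all large $n$. Then $p_n(x)=p_n(y)$ for all large $n$, and so $\phi_n(x)=\phi_n(y)$ for all large $n$. Conversely, suppose that $\phi_n(x)=\phi_n(y)$ for all $n>j$. Then $|p_j(x)-p_j(y)|<1/n$ for all these $n$. Hence $p_j(x)=p_j(y)$ and $(x,y)\in\Rr$. The case $j=0$ shows that $\phi$ is injective. \fin

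\begin{cor}
The orbit relation of a free Cantor action of a finitely generated virtually metanilpotent group embeds continuously into $E_0$.
\end{cor}

\section{AF Relations, Absorption and Orbit Equivalence}\label{sec-abs}

\noindent In this section $G$ is finitely generated and elementary amenable, and the action is free and minimal. We first recall the results to be used.

An \'etale equivalence relation is {\em AF} if it is an increasing union of compact open subrelations, and {\em minimal} if its classes are dense. The compact open subrelations of $\Rr$ are those whose classes form a local partition of $X$. An open subrelation of an AF relation is AF \cite{GPS04}. We write $\Ee\vee\Ee'$ for the equivalence relation generated by $\Ee$ and $\Ee'$.

\begin{itemize}
\item[(A)] A minimal AF relation on the Cantor set is orbit equivalent to the orbit relation of a minimal homeomorphism \cite{GPS95,GPS04}.
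\item[(B)] Two minimal AF relations on $X$ with the same invariant probability measures are orbit equivalent \cite[Theorem 2.3]{GPS95}.
\item[(C)] Let $\Ee$ be a minimal AF relation on $X$, and let $Y_1,Y_2$ be closed sets, each meeting every class at most once. Every homeomorphism $Y_1\to Y_2$ extends to a homeomorphism of $X$ which carries $\Ee$ onto itself. This is a special case of \cite[Lemma 4.15]{GPS04}, and of the pointed Krieger theorem of \cite{MR}.
\item[(D)] The action is almost finite \cite{KN}. Thus, for every finite $F\subset G$ and every $\epsilon>0$, there is a local partition of $X$ into patches $Q$ such that $Fx\subset Q$ for all but at most $\epsilon|Q|$ points $x\in Q$ (see \cite{Ke}).
\end{itemize}

\noindent As in \cite{GPS04,GMPSabs,Ma,MR}, the plan is to find, inside an AF relation, a copy of the extension which is to be absorbed.

\subsection{Nested tilings}

\noindent The first step is the construction of nested tilings used for Euclidean actions in \cite{Fo,BBG}, where every tile is a union of tiles of the preceding level.

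\begin{lem}\label{nested}
There is an increasing sequence $(\Ff_n)_{n\geq0}$ of compact open subrelations of $\Rr$, with $\Ff_0$ the equality relation, such that for $n\geq1$ the clopen set
$$Y_n=\{x\ :\ Sx\mbox{ is not contained in the $\Ff_n$-class of }x\}$$
occupies a proportion at most $1/n$ of each $\Ff_n$-class. Moreover, every nonempty open set meets all the $\Ff_n$-classes when $n$ is large enough.
\end{lem}

\pf Suppose that the $\Ff_n$-classes have diameter in the finite set $D$. Apply (D) with $F=DS$. For a tile $Q$, let $Q^\circ=\{x:DSx\subset Q\}$, and let $\tilde Q$ be the union of the $\Ff_n$-classes whose least point lies in $Q$. The sets $\tilde Q$ are the classes of $\Ff_{n+1}$. We have $SQ^\circ\subset\tilde Q$ and $\tilde Q\setminus Q^\circ\subset D(Q\setminus Q^\circ)$. So $Y_{n+1}$ occupies a proportion at most $\epsilon|D|/(1-\epsilon)$ of $\tilde Q$, and it suffices to take $\epsilon$ small.

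If $O$ is open and nonempty, then $S^jO=X$ for some $j$. For $n>|S^j|$, each $\Ff_n$-class has a point $x$ at distance more than $j$ from the points of $Y_n$ in that class. The class then contains $S^jx$, which meets $O$. \fin

Thus $\Ff=\bigcup\Ff_n$ is a minimal AF relation. Call a closed set {\em thin} if, for every $\epsilon>0$, it has a clopen neighbourhood which occupies a proportion at most $\epsilon$ of each $\Ff_n$-class for some $n$, and hence for all larger $n$. The set $Y=\bigcap Y_n$ is thin. If $s\in S$ and $(x,sx)\notin\Ff$, then both $x$ and $sx$ belong to $Y$. Therefore
\begin{equation}\label{gen}
\Rr=\Ff\vee\Rr|_Y .
\end{equation}

\subsection{Splitting along a thin set}

\begin{lem}\label{split}
Let $Z\subset X$ be closed and thin. There is a minimal AF relation $\Ee\subset\Ff$, with the same invariant probability measures as $\Ff$, such that $Z$ meets each $\Ee$-class at most once and $\Ff=\Ee\vee\Ff|_Z$.
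\end{lem}

\pf Let $m_n$ be the largest cardinality of an $\Ff_n$-class. After passing to a subsequence, we may assume that for each $n\geq0$ some clopen set $O_n\supset Z$ occupies a proportion at most $1/(2m_n)$ of each $\Ff_{n+1}$-class $Q$. Then $Q$ contains at least $|Q\cap O_n|$ classes of $\Ff_n$ which are disjoint from $O_n$.

We build spanning trees of the $\Ff_n$-classes by induction on $n$. In an $\Ff_{n+1}$-class $Q$, we add edges one at a time. First, each point of $Q\cap O_n$ is joined to a point of an $\Ff_n$-class in $Q$ which is disjoint from $O_n$, a different class being used for each point. Then further edges are added, without creating cycles, until $Q$ is connected. The edges are arbitrary pairs of points of $Q$, and all choices are made locally.

At the moment when it is added, an edge joins two finite trees. Call the edge {\em bad} if both trees meet $Z$, and {\em good} otherwise. Let $\Ee$ be the equivalence relation generated by the good edges. Since $Z$ is closed and the shapes of the two trees are locally constant, the good edges form an open subset of $\Ff$. Hence $\Ee$ is open in $\Ff$, and so it is AF.

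Every finite tree which occurs in the construction has the following property, by induction on its number of edges. If it misses $Z$, it is connected by good edges. If it meets $Z$, each of its components for the good edges contains exactly one point of $Z$. Consequently, an $\Ff$-class which misses $Z$ is an $\Ee$-class, and every other $\Ff$-class splits into $\Ee$-classes containing exactly one point of $Z$ each. In particular $\Ff=\Ee\vee\Ff|_Z$.

For every $n$, each point of $Z$ is joined by a good edge to an $\Ff_n$-class which misses $Z$. Its $\Ee$-class contains all these classes, and is therefore dense. So $\Ee$ is minimal.

Finally, $Z$ is null for every $\Ee$-invariant probability measure, since it meets each of the infinite classes of $\Ee$ at most once. Its $\Ee$-saturation, which is also its $\Ff$-saturation, is then null, and outside this set $\Ee$ and $\Ff$ agree. Hence the measure is $\Ff$-invariant. \fin

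\begin{lem}\label{copy}
For any nonempty finite sets $A_j$, there is a continuous injection $\psi:\prod_{j\geq1}A_j\to X$ with thin image, such that $(\psi(w),\psi(w'))\in\Ff$ if and only if $w$ and $w'$ are tail equivalent.
\end{lem}

\pf We construct integers $0=n_0<n_1<\cdots$, nonempty clopen sets $O_0=X,O_1,\dots$, and for each $j\geq1$ distinct elements $h_{j,a}\in G$, $a\in A_j$. For a word $w=(w_1,\dots,w_j)$ we write $g_w=h_{1,w_1}\cdots h_{j,w_j}$.

By Lemma \ref{nested}, we can choose $n_j$ so large that each $\Ff_{n_j}$-class has at least $j|A_1|\cdots|A_j|$ points, and has at least $|A_j|$ points in $O_{j-1}$. Pick $x\in X$, and pick the $h_{j,a}$ so that the points $h_{j,a}x$ lie in $O_{j-1}$ and in the $\Ff_{n_j}$-class of $x$. Let $O_j$ be a clopen neighbourhood of $x$ on which this remains true. We take it so small that it meets each $\Ff_{n_j}$-class at most once, and that the sets $g_wO_j$, for $w$ of length $j$, have diameter less than $1/j$ in $\RM$.

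By induction, for $y\in O_j$ the points $g_wy$ are distinct and $\Ff_{n_j}$-equivalent to $y$. So the sets $g_wO_j$ are disjoint, and their union occupies a proportion at most $1/j$ of each $\Ff_{n_j}$-class. For an infinite word $w$, let $\psi(w)$ be the unique point of the decreasing intersection $\bigcap_jg_{(w_1,\dots,w_j)}O_j$. Then $\psi$ is a continuous injection with thin image. The point $g_{(w_1,\dots,w_j)}^{-1}\psi(w)$ is the only point of $O_j$ in the $\Ff_{n_j}$-class of $\psi(w)$. It depends only on $(w_i)_{i>j}$, and it determines this tail because $\psi$ is injective. The last assertion follows. \fin

\subsection{The orbit equivalence}

\noindent{\it Proof of Theorem \ref{absorb}.} Let $\phi$ be given by Proposition \ref{tail}, and $\psi$ by Lemma \ref{copy} for the same sets $A_n$. The map $\psi\circ\phi$ is a homeomorphism of $Y$ onto a thin closed set $Y'$, and it carries $\Rr|_Y$ onto $\Ff|_{Y'}$. Apply Lemma \ref{split} to $Y$ and to $Y'$, and call the resulting relations $\Ee$ and $\Ee'$. By (\ref{gen}),
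$$\Rr=\Ee\vee\Rr|_Y,\qquad\Ff=\Ee'\vee\Ff|_{Y'} .$$
The minimal AF relations $\Ee$ and $\Ee'$ have the same invariant probability measures. By (B), a homeomorphism $h_0$ of $X$ carries $\Ee$ onto $\Ee'$. Each of the closed sets $h_0(Y)$ and $Y'$ meets every $\Ee'$-class at most once. By (C), the homeomorphism $\psi\circ\phi\circ h_0^{-1}$ between them extends to a homeomorphism $h_1$ of $X$ which preserves $\Ee'$.

Then $h_1\circ h_0$ carries $\Ee$ onto $\Ee'$, and $\Rr|_Y$ onto $\Ff|_{Y'}$. It therefore carries $\Rr$ onto the minimal AF relation $\Ff$, and (A) concludes the proof. \fin

\noindent A virtually metanilpotent group is elementary amenable, so Theorem \ref{main} follows from Theorems \ref{cuts} and \ref{absorb}.

\end{document}
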